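# Computational Limits of Temporal Grouping in Dynamic Networks: Tensor Hardness from Planted Clique

Claude

*Autonomous unpublished manuscript*

**Abstract.** Common-individual models describe a dynamic network by a shared baseline and a low-rank change that affects some nodes at an unknown group of time points. We ask how weak such a change can be and still be found in polynomial time. If $s$ of $N$ nodes change at $m$ of $T$ time points, the critical effect size on the logit scale is given, up to $N^{o(1)}$ factors, by $\lambda_c^2=\min(1,N/s^2)\min(1,\sqrt T/m)$. Above it, we recover the changed nodes exactly. Below it, we prove hardness by reduction from problems on ordinary graphs. The standard planted clique conjecture suffices when the change is sufficiently sparse, and its bipartite version covers all polynomial regimes. The main step converts a graph with a planted clique into a three-way tensor with a planted block and independent noise, with almost no loss of signal per entry. It also shows that planted clique implies hardness of planted dense subhypergraph detection. A second reduction shows that bipartite planted clique implies the conjectured threshold for tensor PCA.

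*Keywords:* Average-case reduction, Statistical-computational gap, Temporal clustering, Sparse perturbations

## 1 Introduction

A dynamic network is a sequence of graphs on a common set of nodes. Much of its structure usually persists, while a few nodes behave differently during certain periods. Latent space models with shared and individual components are designed to separate the two (Wang et al., 2019; MacDonald et al., 2022). The Sparse STANE model of Bai, Fan, Fang and Zhang (2025) adds two features: the time points fall into unknown groups, and each group-specific component is supported on a subset of the nodes. The purpose is to pool evidence across a group, and so learn who changed and when.

It is not known how far an efficient method can carry out this pooling. The selection theorem of Bai et al. concerns a local minimizer of a nonconvex criterion. Its conditions keep the logits bounded and make each change have Frobenius norm of order $N$, so a constant fraction of the nodes must change. For weaker changes there is a circular difficulty. Pooling over time requires the groups, and finding the groups requires the changed nodes.

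For a single matrix, such difficulties are explained by reductions from planted clique (Berthet and Rigollet, 2013; Ma and Wu, 2015; Brennan et al., 2018). For tensors, sharp evidence has taken two other forms. The first is a lower bound for low-degree polynomials, as for sparse tensor PCA (Choo and d'Orsi, 2021), low-rank mixtures (Lyu and Xia, 2023) and multilayer block models (Lei et al., 2024). The second assumes hardness of a problem that is already of higher order, such as hypergraphic planted clique (Zhang and Xia, 2018; Brennan and Bresler, 2020; Luo and Zhang, 2022) or noisy $k$-XOR (Bresler and Harbuzova, 2026).

Luo and Zhang (2020) posed the problem of deriving the hypergraph assumption from ordinary planted clique, and Lei et al. asked for a reduction for multilayer networks. The direct approach splits one graph into $m$ noisy snapshots. This divides the squared signal by $m$, and reaches only the threshold that applies when the groups are known.

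The main contributions of this article are as follows.

- We reduce ordinary planted clique to a planted block problem for three-way tensors, with signal $N^{-\varepsilon}$ per entry for any $\varepsilon>0$. To our knowledge, no earlier reduction from planted clique reaches the computational threshold of a problem with three hidden modes of polynomial size.
- We deduce that sufficiently sparse changes in a dynamic network cannot be found efficiently at any polynomially small effect size. This includes changes that simple thresholding finds once the groups are revealed.
- Under the bipartite planted clique conjecture, we determine the threshold exponent for all polynomial choices of $s$, $m$ and $T$, and give a matching algorithm that does not know the baseline.
- We obtain hardness of planted dense subhypergraph detection and of tensor PCA from assumptions about graphs.

Section 2 presents the model, the estimator and the reduction. Section 3 states the theoretical results, and Section 4 concludes. All proofs are in Appendix A.

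## 2 Models and methodology

### 2.1 Notations

We write $\|\cdot\|$ for the Euclidean or spectral norm, $\|\cdot\|_F$ for the Frobenius norm, $\circ$ for the outer product, and $\mathbf 1_K$ for the indicator vector of a set $K$. Let $a\wedge b=\min(a,b)$, $\sigma(x)=1/(1+e^{-x})$ and $\ell=\log N$. An array is *standard* if its entries are independent $\mathcal N(0,1)$ variables, and $G$ always denotes such an array. Total variation distance is abbreviated TV, and "w.h.p." means with probability tending to one.

Algorithms may be randomized. As is customary, we describe reductions using real arithmetic and exact sampling from univariate laws. See Ma and Wu (2015) for discretization.

### 2.2 Model

We observe symmetric adjacency matrices $A^{(1)},\dots,A^{(T)}$ on $N$ nodes, with zero diagonals. For $i<j$, the entries are independent Bernoulli variables with
$$
\operatorname{logit}P^{(t)}_{ij}=S_{ij}+\lambda\,w_t\,u_iu_j. \tag{1}
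$$
The changed nodes are $H=\operatorname{supp}(u)$, and the active time points are $\mathcal A=\operatorname{supp}(w)$. The null model has $\lambda=0$. If $S=ZZ^\top$, then (1) is a Sparse STANE model up to normalization: the embedding is $u$ on the active group and zero elsewhere, and $V^{(t)}=\lambda w_t$. Lower bounds for (1) therefore apply to that larger model.

Fix rational exponents $0<\alpha\le1$, $0<\beta\le\gamma$ and $\eta>0$, and set
$$
s=N^\alpha,\qquad m=N^\beta,\qquad T=\lceil N^\gamma\rceil,\qquad \lambda=N^{-\eta}.
$$
Define the total signal and its critical value by
$$
\mathcal E=\lambda^2s^2m,\qquad \mathcal E_c=\lambda_c^2s^2m=(s\wedge\sqrt N)^2(m\wedge\sqrt T). \tag{2}
$$

### 2.3 Parameter estimation

The estimator removes the baseline by differencing and then uses standard covariance or spectral statistics. It returns estimates $\hat u$ and $\hat w$ of the sign patterns of $u$ and $w$.

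**Algorithm 1.**

1. Permute the time points at random and form two batches, each of $\lfloor T/4\rfloor$ pairs, with all pairs disjoint. For a pair $q=(t,t')$, put $B^q=A^{(t)}-A^{(t')}$.
2. If $\alpha\le1/2$, compute $\sum_qB^q_{ik}B^q_{jk}$ over the first batch for all distinct $i,j,k$. Whenever its absolute value exceeds $2\ell\sqrt T$, declare $i$ and $j$ changed, with relative sign equal to that of the sum. This defines $\hat u$. Go to step 5.
3. If $\alpha>1/2$, split the nodes at random into $\mathcal N_1,\mathcal N_2,\mathcal N_3$ and use the first batch. If $\beta\le\gamma/2$, take the block $B^q[\mathcal N_1,\mathcal N_2]$ of largest spectral norm. Otherwise take $\sum_qB^q[\mathcal N_1,\mathcal N_3]B^q[\mathcal N_2,\mathcal N_3]^\top$. Let $x$ be the leading left singular vector, extended by zeros.
4. For each node $i$, let $x^{(i)}$ be $x$ with coordinate $i$ set to zero. On the second batch, compute $y_q=x^{(i)\top}B^qx^{(i)}$ and $r_q=(B^qx^{(i)})_i$. Put $h_q=y_q\mathbb 1\{|y_q|>\ell\}$ if $\beta\le\gamma/2$, and $h_q=y_q$ otherwise. Set $\hat u_i=\operatorname{sign}\langle h,r\rangle$ if $|\langle h,r\rangle|>2\ell\|h\|$, and $\hat u_i=0$ otherwise.
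5. Compute $f_t=\sum_{i<j}\hat u_i\hat u_jA^{(t)}_{ij}$ and its time average $\bar f$. Set $\hat w_t=\operatorname{sign}(f_t-\bar f)$ if $|f_t-\bar f|\ge\max_{t'}|f_{t'}-\bar f|/(2\ell)$, and $\hat w_t=0$ otherwise.

### 2.4 Lifting a graph to a tensor

Let $O=\{1,2,3\}$ and $I=\{4,5,6,7\}$, whose elements we call output and internal vertices. Let $E$ be the set of 18 pairs in $O\cup I$ that are not contained in $O$. Vertex $v$ carries an index $x_v\in\{1,\dots,n_v\}$, where $n_v=n$ for $v\in I$, and an unknown subset $K_v$ of these indices.

Known transformations turn the blocks of a planted clique graph into independent matrices
$$
X^{vv'}=\mu\,\mathbf 1_{K_v}\mathbf 1_{K_{v'}}^\top+G^{vv'},\qquad \{v,v'\}\in E, \tag{3}
$$
with $\mu$ of order $1/\log n$. We combine them as follows, writing $x_e$ for the two indices on the pair $e$.

**Algorithm 2.** Let $\kappa=(\log n)^{-10}$.

1. Compute the $n_1\times n_2\times n_3$ tensor
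$$
\Psi_{x_1x_2x_3}=n^{-2}\sum_{x_4,x_5,x_6,x_7}\ \prod_{e\in E}X^e_{x_e}.
$$
2. Write $\operatorname{vec}\Psi=L\operatorname{vec}X^{45}$, where $L$ is determined by the other 17 matrices.
3. If $\kappa\|L\|\le1$, return $\kappa\operatorname{vec}\Psi+(\mathrm{Id}-\kappa^2LL^\top)^{1/2}G'$ with a fresh standard vector $G'$. Otherwise return zero.

The entries of $\Psi$ are dependent. However, given the other matrices, $\Psi$ is Gaussian with a covariance that the algorithm knows, and step 3 completes that covariance to the identity.

Covariance completion is used by Brennan and Bresler (2020) with design matrices chosen by the reduction. Products of independent blocks appear in Bresler and Harbuzova (2025), and tensors of subgraph parities in Frieze and Kannan (2008). The new feature here is that $L$ is built from the same instance. It has small norm, yet it sends the unknown rank-one matrix to a rank-one tensor plus a statistically invisible remainder.

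## 3 Theoretical guarantees

We begin with the two reductions. They are unconditional.

**Proposition 1.** *Let $n\to\infty$, $0\le\mu\le1$ and $p\le n^{-1/2}$. Suppose that $n_v\le n$, $pn_v\ge1$ and $pn_v/2\le|K_v|\le2pn_v$ for every $v$, and that $n_1n_2n_3\le n^{2-c}$ for a constant $c>0$. On input (3), the output of Algorithm 2 is within $o(1)$ in TV of*
$$
\theta\,\mathbf 1_{K_1}\circ\mathbf 1_{K_2}\circ\mathbf 1_{K_3}+G,\qquad \theta=\kappa\mu^{18}n^{-2}\prod_{v\in I}|K_v|,
$$
*uniformly over the sets $K_v$.*

The case $\mu=0$ covers the null. For a clique of size $n^{1/2-\delta}$, the signal $\theta$ is $n^{-4\delta}$ up to logarithms. The third mode is thus gained at an arbitrarily small polynomial cost. If one side of the graph is much larger than the other, a simpler construction gives tensors of every order.

**Proposition 2.** *Fix $r\ge2$, and let $n=d^{4r}\to\infty$. Let $X^1,\dots,X^r$ be independent $d\times n$ matrices of the form $\mu\mathbf 1_K\mathbf 1_{K'}^\top+G$, where $0\le\mu\le1$ and $|K'|\le\sqrt n$. A polynomial-time map sends them to within $o(1)$ in TV of $\theta\,\mathbf 1_K^{\circ r}+G$, where $\theta=\mu^r|K'|/(2\sqrt n)$.*

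For model (1) we impose three conditions.

- **(C1)** $\max_{i,j}|S_{ij}|\le\tau$ for a constant $\tau>0$.
- **(C2)** $s/\ell\le|H|\le s$ and $m/\ell\le|\mathcal A|\le m$. The nonzero entries of $u$ and $w$ have absolute values in $[1,\ell]$.
- **(C3)** $\sum_tw_t=0$.

Conditions (C1) and (C3) correspond to the boundedness and centering conditions of Bai et al. Condition (C2) fixes the size and scale of the change up to logarithms.

The lower bounds use one of the following conjectures. In each, the planted sets are uniformly random, and "indistinguishable" means that every polynomial-time test has type I plus type II error at least $1-o(1)$.

- **(PC)** For each $\delta\in(0,1/2)$, the Erdős–Rényi graph on $n$ vertices with edge probability $1/2$ is indistinguishable from the same graph with a planted clique of size $\lfloor n^{1/2-\delta}\rfloor$.
- **(BPC)** For each $\delta\in(0,1/2)$ and integer $C\ge1$, the random bipartite graph with sides $d$ and $n=d^C$ and edge probability $1/2$ is indistinguishable from the same graph with a planted $\lfloor d^{1/2-\delta}\rfloor\times\lfloor n^{1/2-\delta}\rfloor$ biclique.

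The first is the standard planted clique conjecture. The second is a weak form of the bipartite conjecture of Brennan and Bresler (2020).

We call model (1) **hard** if, even with the known baseline $S=\tau\mathbf 1\mathbf 1^\top$, no polynomial-time algorithm achieves any of the following uniformly over (C2)–(C3) for all large $N$:

1. testing against the null with total error bounded away from one;
2. returning, with probability bounded away from zero, a unit vector whose absolute correlation with $u$ is at least $\ell^{-2}$, or doing the same for $w$;
3. returning, with probability bounded away from zero, the set $H$ (if $\alpha<1$), or doing the same for $\mathcal A$ (if $\beta<\gamma$).

**Theorem 1.** *Assume (PC). If $3\alpha+\beta<1$ and $2\alpha+2\beta<\gamma$, then $\lambda_c=1$ and model (1) is hard for every $\eta>0$.*

**Theorem 2.** *Assume (BPC). For all $\alpha,\beta,\gamma$, model (1) is hard if $\lambda\le N^{-\varepsilon}\lambda_c$ for some $\varepsilon>0$.*

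The next result shows that the exponent in Theorem 2 cannot be improved.

**Theorem 3.** *Assume (C1)–(C3), with $S$ unknown, and fix $\varepsilon>0$.*

*(a) Suppose $\lambda\ge N^\varepsilon\lambda_c$. Then w.h.p. Algorithm 1 returns $\hat u=\pm\operatorname{sign}(u)$, while under the null it returns $\hat u=0$. If also $\lambda s\ge N^\varepsilon$, then w.h.p. $\hat w=\operatorname{sign}(w)$.*

*(b) If $\mathcal E\ge N^\varepsilon(s+m)$, an exhaustive search tests against the null with vanishing error.*

As an example, take $T=N$ and $s=m=N^{1/5}$. Exhaustive search detects effects down to about $N^{-1/5}$. If the signs of $w$ are revealed, one can contrast the two active groups and threshold entrywise, which works down to about $m^{-1/2}=N^{-1/10}$. If they are not revealed, Theorem 1 rules out even $\lambda=N^{-0.001}$.

The reductions also apply to the standard tensor problems.

**Corollary 1.** *Fix $\varepsilon>0$.*

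*(a) Assume (PC), and let $0<\alpha<1/4$. Select each of $N$ vertices independently with probability $N^{\alpha-1}$. The random 3-uniform hypergraph of density $1/2$ is indistinguishable from the one whose density on the selected set is raised to $1/2+N^{-\varepsilon}$.*

*(b) Assume (BPC), and let $r\ge3$. The same conclusion holds for $r$-uniform hypergraphs with a uniformly random planted set of size $\lfloor N^\alpha\rfloor$, for any $0<\alpha<1/2$. Moreover, $G$ is indistinguishable from $N^{r/4-\varepsilon}x^{\circ r}+G$, where $x$ is uniform on the unit sphere of $\mathbb R^N$.*

For $\varepsilon<\alpha$, the problem in (a) is statistically solvable. Part (a) thus answers a dense-subgraph version of the question of Luo and Zhang (2020) for planted sets of size below $N^{1/4}$. The exponent $r/4$ in (b) is sharp, because the Frobenius norm detects any spike of strength much larger than $N^{r/4}$.

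## 4 Conclusions

Unknown temporal groups impose a polynomial computational cost on finding changes in a dynamic network. We have identified the exponent of the resulting threshold and derived it from conjectures about graphs. The cost comes from allowing arbitrary groups: if the groups are a bounded number of time intervals, they can be enumerated.

Several questions remain open. Ordinary planted clique gives only the sparse range of Theorem 1, because Algorithm 2 needs the output to have fewer entries than the input. Corollary 1 plants a dense subhypergraph rather than a clique, so it does not fully settle the problem of Luo and Zhang. Finally, the matching algorithm assumes bounded logits and a rank-one change. In particular, we do not obtain a sharp reduction for the sparse graphs studied by Lei et al. (2024).

## Appendix A: Proofs

### A.1 Preliminaries

We use four standard facts. For (F2) and (F3), see Ma and Wu (2015) and Brennan et al. (2018).

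**(F1) Gaussian distances.** By Pinsker's inequality, $\mathcal N(a,\mathrm{Id})$ is within $\|a-b\|$ in TV of $\mathcal N(b,\mathrm{Id})$. For $\Sigma\succeq0$, it is within $\|\Sigma\|_F$ of $\mathcal N(a,\mathrm{Id}+\Sigma)$.

**(F2) Cloning.** If $Y=\Theta+G$ and $G'$ is fresh, then $(Y\pm G')/\sqrt2$ are independent given $\Theta$. Each has mean $\Theta/\sqrt2$ and standard noise. Similarly, $aY+\sqrt{1-a^2}\,G'$ multiplies the mean by any $a\in[0,1]$.

**(F3) Gaussianization.** Let $\phi$ be the standard normal density and $\mu=1/\log n$. Replace an edge by a draw with density proportional to $\phi(x-\mu)$, and a non-edge by a draw with density proportional to $2\phi(x)-\phi(x-\mu)$. Restrict both to $|x|\le1/(2\mu)$, where they are nonnegative. Up to TV error $e^{-\Omega(\log^2n)}$, a planted edge becomes $\mathcal N(\mu,1)$ and a fair coin becomes $\mathcal N(0,1)$.

**(F4) Completion.** Suppose $\|L\|\le1$, and $L$ is independent of the independent standard vectors $G,G'$. Given $L$, the vector $L(\Theta+G)+(\mathrm{Id}-LL^\top)^{1/2}G'$ has law $\mathcal N(L\Theta,\mathrm{Id})$.

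The following is a Gaussian version of the graph matrix bound of Ahn et al. (2016). The proof by iteration follows Bandeira et al. (2025).

**Lemma 1.** *Let $(V,F)$ be a fixed graph, and let $R_0,C_0\subseteq V$. Each vertex $v$ has an index $x_v$ taking $\nu_v\le n$ values. Each edge $f\in F$ has an independent standard matrix $G^f$. With $\mathbf e$ denoting coordinate vectors, put*
$$
L=\sum_x\Big(\prod_{f\in F}G^f_{x_f}\Big)\mathbf e_{x_{R_0}}\mathbf e_{x_{C_0}}^\top .
$$
*Let $J$ be the set of vertices outside $R_0\cup C_0$ that lie on no edge, and let $\Phi=\prod_{v\in V}\nu_v\prod_{v\in J}\nu_v$. Then $\mathbb E\|L\|_F^2=\Phi$ and*
$$
\mathbb E\|L\|\le O(\log n)^{|F|/2}\max_{(R,C)}\Big(\Phi\Big/\prod_{v\in R\cap C}\nu_v\Big)^{1/2}.
$$
*The maximum is over pairs obtained from $(R_0,C_0)$ by adding, for each edge, both of its endpoints to one of the two sets.*

*Proof.* Distinct monomials are orthonormal, and each is repeated $\prod_{v\in J}\nu_v$ times within an entry. This gives the first identity.

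For fixed matrices $B_a$ with dimensions at most $D$ and independent standard normal $g_a$, Tropp (2015, Theorem 4.1.1) gives
$$
\mathbb E\Big\|\sum_ag_aB_a\Big\|\le\sqrt{2\log(2D)}\,\max\Big\{\Big\|\sum_aB_aB_a^\top\Big\|,\Big\|\sum_aB_a^\top B_a\Big\|\Big\}^{1/2}.
$$
The two square roots are the norms of the horizontal and vertical concatenations of the $B_a$. Apply this to the entries of one $G^f$, conditionally on the other matrices. After deleting zero rows and columns, the concatenations have the same form as $L$, with $f$ removed from $F$ and its endpoints added to $C_0$ or to $R_0$. Bound the maximum by the sum and repeat.

When no edges remain, the matrix is block diagonal over $x_{R\cap C}$. Each block has $\prod_{v\in R\triangle C}\nu_v$ entries, all equal to $\prod_{v\in J}\nu_v$. Its squared norm is therefore $\Phi/\prod_{v\in R\cap C}\nu_v$. ∎

### A.2 Proof of Proposition 1

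Put $\Pi=n_1n_2n_3$ and $\rho=\Pi/n^2\le n^{-c}$. The assumptions give
$$
\Pi p^3\ge1,\qquad \Pi p^4\le\rho. \tag{4}
$$

**Expansion.** Let $e$ be the pair $45$ or $67$, and let $M\subseteq E\setminus\{e\}$. In $\Psi$, replace $X^{vv'}$ by $\mathbf 1_{K_v}\mathbf 1_{K_{v'}}^\top$ for pairs in $M$. Replace it by $G^{vv'}$ for pairs in $F=E\setminus(M\cup\{e\})$. Let $L_{e,M}$ be the resulting coefficient matrix of $\operatorname{vec}X^e$. We also allow $e=\varnothing$, in which case $F=E\setminus M$ and $L_{\varnothing,M}$ is the resulting tensor, viewed as a vector. There are only boundedly many choices of $(e,M)$.

Let $W$ be the set of endpoints of pairs in $M$. Lemma 1 applies to $n^2L_{e,M}$ with $R_0=O$ and $C_0=e$, taking $\nu_v=|K_v|$ for $v\in W$ and $\nu_v=n_v$ otherwise. The set $J$ consists of the internal vertices all of whose pairs lie in $M$. Define
$$
a=|W\cap O|,\qquad b=|W\cap I|-|J|.
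$$
Since $p^2n\le1$,
$$
\mathbb E\|L_{e,M}\|_F^2=n^{-4}\Phi=O\big(\Pi p^{a+b}(p^2n)^{|J|}\big)=O(\Pi p^{a+b}). \tag{5}
$$

*Case $a=3$.* We claim that $b\ge1$ unless $M=E$. Some internal vertex lies in $W$. If $b=0$, all its pairs lie in $M$, so every internal vertex lies in $W$ and hence in $J$. This forces $M=E$. By (4) and (5),
$$
\mathbb E\|L_{e,M}\|_F^2=O(\rho)\qquad\text{if }a=3\text{ and }M\ne E. \tag{6}
$$

*Case $a\le2$.* Every vertex of the nonempty set $O\setminus W$ is joined by $F$ to all four internal vertices. Thus $J=\varnothing$ and $b=|W\cap I|$. Suppose $e\ne\varnothing$, put $b'=|(W\cap I)\setminus e|$, and consider a pair $(R,C)$ in Lemma 1.

- If $e\subseteq R$, then $e\subseteq R\cap C$. Dividing (5) by $\prod_{v\in e}\nu_v$ gives $O(\rho p^{a+b'})$.
- Otherwise, some $y\in e$ is outside $R$. Each edge $\{j,y\}$ with $j\in O\setminus W$ was then added to $C$, so $O\setminus W\subseteq R\cap C$. Dividing (5) by $\prod_{j\in O\setminus W}n_j$ gives $O\big(p^b\prod_{j\in W\cap O}pn_j\big)$.

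Because $pn_j\ge1$ and $b\ge b'$, Markov's inequality yields
$$
\|L_{e,M}\|^2=O_P\Big(\log^{17}n\,\big[p^{b'}+\Pi p^{3+b}\,\mathbb 1\{a\ge1\}\big]\Big)\qquad\text{if }a\le2. \tag{7}
$$

**Step 1: removing the noise in $X^{45}$.** We have $L=\sum_M\mu^{|M|}L_{45,M}$. In (7), $a\ge1$ implies $b\ge1$, so the bracket is at most $2$. Together with (6), this gives $\|L\|=O_P(\log^{17/2}n)$. Hence $\kappa\|L\|\le1$ w.h.p.

By (F4), the output is within $o(1)$ in TV of $\kappa\Psi_1+G$. Here $\Psi_1$ is $\Psi$ with $X^{45}$ replaced by its mean, and $G$ is independent of the other 17 matrices.

**Step 2: removing the noise in $X^{67}$.** Let $\Psi_2$ be $\Psi_1$ with $X^{67}$ replaced by its mean. Put $L'=\sum_{M\ni45}\mu^{|M|}L_{67,M}$. Given the remaining 16 matrices,
$$
\kappa\Psi_1+G\sim\mathcal N\big(\kappa\Psi_2,\ \mathrm{Id}+\kappa^2L'L'^\top\big).
$$
For every term of $L'$, we claim that
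$$
\|L_{67,M}\|^2\,\|L_{67,M}\|_F^2=O_P(\rho\log^{17}n). \tag{8}
$$
For $a=3$, this follows from (6). For $a\le2$, we have $b\ge b'=2$, and we multiply (5) by (7). Apart from the logarithm, the product is $O_P(\Pi p^4)$ if $a=0$. If $a\in\{1,2\}$, it is
$$
O_P\big(\Pi p^3(p^2+\Pi p^5)\big)=O_P(\Pi^2p^8).
$$
In both cases (4) gives (8).

The triangle inequality for the Schatten 4-norm now gives
$$
\|L'L'^\top\|_F^{1/2}\le\sum_{M\ni45}\big(\|L_{67,M}\|\,\|L_{67,M}\|_F\big)^{1/2}=o_P(1).
$$
Applying (F1) conditionally, the TV distance between $\kappa\Psi_1+G$ and $\kappa\Psi_2+G$ is at most $\mathbb E\min(1,\|L'L'^\top\|_F)=o(1)$.

**Step 3: removing the remaining noise.** We have $\Psi_2=\sum_{M\supseteq\{45,67\}}\mu^{|M|}L_{\varnothing,M}$. After multiplication by $\kappa$, the term $M=E$ is $\theta\,\mathbf 1_{K_1}\circ\mathbf 1_{K_2}\circ\mathbf 1_{K_3}$. Every other term has expected squared norm $O(\rho)$. For $a=3$ this is (6), and for $a\le2$ it follows from (5), because now $b=4$. One more application of (F1) completes the proof. ∎

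### A.3 Proof of Proposition 2

Let $B$ be the $d^{r-1}\times n$ matrix whose column $a$ is $n^{-1/2}X^2_{\cdot a}\otimes\cdots\otimes X^r_{\cdot a}$. Each entry of $BB^\top-\mathrm{Id}$ is an average of $n$ independent variables with bounded second moments. All but $|K'|\le\sqrt n$ of them are centered. Hence $\mathbb E\|BB^\top-\mathrm{Id}\|_F^2=O(d^{2r}/n)=o(1)$, and $\|B\|\le2$ w.h.p.

Apply (F4) to the linear map $X^1\mapsto X^1B^\top/2$. Up to $o(1)$ in TV, the result is
$$
\frac{\mu}{2\sqrt n}\sum_{a\in K'}\mathbf 1_K\circ X^2_{\cdot a}\circ\cdots\circ X^r_{\cdot a}+G,
$$
with $G$ independent of the sum. The first term has mean $\theta\mathbf 1_K^{\circ r}$. Its expected squared distance from this mean is $O(d^r|K'|/n)=O(d^{-r})$. Now apply (F1). ∎

### A.4 Proofs of Theorems 1 and 2 and Corollary 1

We first pass from Gaussian tensors to networks.

**Lemma 2.** *Suppose that for every $\varepsilon'>0$ there is a polynomial-time map from an indistinguishable pair of distributions, of size polynomially related to $N$, to $d_1\times d_1\times d_3$ tensors with the following properties.*

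- *The dimensions satisfy $d_1\le N/2$ and $d_3\le T/4$.*
- *Up to $o(1)$ in TV, the null output is $G$ and the planted output is $\theta\mathbf 1_K\circ\mathbf 1_K\circ\mathbf 1_{K'}+G$.*
- *In probability, $|K|/s_1\to1$ and $|K'|/m_1\to1$. The numbers $\theta$, $s_1\le s/\ell$ and $m_1\le m/\ell$ are known, and $\theta^2s_1^2m_1\ge N^{-\varepsilon'}\mathcal E_c$.*

*Then model (1) is hard whenever $\lambda\le N^{-\varepsilon}\lambda_c$ for some $\varepsilon>0$.*

*Proof.* Take $\varepsilon'$ small in terms of $\varepsilon,\alpha,\beta,\gamma$.

**Spreading the supports.** This step is a form of the reflection cloning of Brennan et al. (2018). Let $h_1$ be the largest power of two with $h_1s_1\le s/\sqrt\ell$. Pad the first two modes with standard noise to length $N'$, the largest multiple of $h_1$ not exceeding $N$. Permute their coordinates at random, and apply an orthogonal Hadamard matrix to each block of $h_1$ coordinates. Use the same transformation in both modes. The noise remains standard, and $\mathbf 1_K$ becomes $h_1^{-1/2}u$ for an integer vector $u$.

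An element of $K$ shares its block with another with probability at most $|K|h_1/N'=O(\ell^{-1/2})$. Thus w.h.p. at least half of them are alone, and the support of $u$ has size between $h_1|K|/2$ and $h_1|K|$. The probability that some block contains at least $j=\lfloor\ell\rfloor$ elements is at most $N/j!=o(1)$. Therefore $u$ satisfies (C2) w.h.p.

Treat the third mode in the same way, with $\lfloor T/2\rfloor$ in place of $N$ and with $h_3$ the largest power of two such that $h_3m_1\le m/\sqrt\ell$. Clone the tensor, negate one copy, and concatenate the two along time. The time vector $w$ now satisfies (C3), and satisfies (C2) w.h.p.

Pad to $N\times N\times T$ and clone once more. We obtain tensors $Y,Y'$ with independent standard noise and common mean $\lambda_1u\circ u\circ w$, where
$$
\lambda_1=\frac{\theta}{2h_1\sqrt{h_3}}\ge N^{-\varepsilon'/2}\lambda_c. \tag{9}
$$
Under the null, both means are zero.

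**Producing logistic edges.** We use the representation of the logistic law as a normal scale mixture (Andrews and Mallows, 1974). Let $V=\sum_{j\ge1}2\xi_j/j^2$, with independent unit exponentials $\xi_j$. Then
$$
\mathbb Ee^{-z^2V/2}=\prod_{j\ge1}(1+z^2/j^2)^{-1}=\frac{\pi z}{\sinh\pi z},
$$
which is the logistic characteristic function. So a normal variable with random variance $V$ is logistic. Markov's inequality with $z=\ell^2$ also gives $\mathbb P(V<\ell^{-2})\le e^{-\ell^2}$ for large $N$.

By (9), $c=\lambda/\lambda_1\le1/\ell$. For each $i<j$ and $t$, draw a fresh $V$ and a fresh $g\sim\mathcal N(0,1)$, and set
$$
A^{(t)}_{ij}=\mathbb 1\Big\{S_{ij}+cY_{ijt}+\sqrt{(V-c^2)_+}\;g>0\Big\}.
$$
When $V\ge c^2$, the total noise inside the braces is $\mathcal N(0,V)$. The network is therefore within $N^2Te^{-\ell^2}=o(1)$ in TV of model (1), or of its null. A test with total error bounded away from one would distinguish the original pair. This rules out the first task.

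**From estimation to testing.** Consider a $d\times D$ matrix $\Theta+G$ of polynomial size, where $\Theta$ has at most $q$ nonzero columns. Reject if some column has squared norm above $d+\ell^2\sqrt d$, or if the squared Frobenius norm exceeds $dD+\ell^2\sqrt{dD}$. By chi-squared tail bounds, the type I error is $o(1)$. By Chebyshev's inequality, applied to the strongest column or to the whole matrix, the power tends to one if
$$
\|\Theta\|_F^2\ge\ell^3\sqrt d\,(q\wedge\sqrt D). \tag{10}
$$

Run the supposed estimator on the network, and apply this test to the array formed from $Y'$ as in the table. Write $s_0=s\wedge\sqrt N$ and $m_0=m\wedge\sqrt T$, so that $\mathcal E_c=s_0^2m_0$.

| Estimate | Array formed from $Y'$ | Bound on $\sqrt d\,(q\wedge\sqrt D)$ on success |
|---|---|---|
| Unit vector $x$ for $u$ | $(x^\top Y'_{\cdot\cdot t}x)_t$, as one row | $m_0$ |
| Unit vector $z$ for $w$ | $\sum_tz_tY'_{\cdot\cdot t}$, as one row | $s_0^2$ |
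| Set $\hat H$ | Restriction to $\hat H\times\hat H$, one column per time | $sm_0$ |
| Set $\hat{\mathcal A}$ | Restriction to $\hat{\mathcal A}$, one column per node pair | $\sqrt m\,s_0^2$ |

Under the null, the estimate is independent of $Y'$, so the array is standard. Under the alternative, the estimate is independent of the noise in $Y'$. When it succeeds, (9) and (C2) give $\|\Theta\|_F^2\ge N^{-\varepsilon'}\mathcal E_c/\ell^{O(1)}$.

Each entry of the last column is polynomially smaller than $\mathcal E_c$. The third row uses $\alpha<1$, and the fourth uses $\beta<\gamma$. Hence (10) holds for small $\varepsilon'$. We obtain a test with vanishing type I error and power bounded away from zero, which is a contradiction. ∎

**Proof of Theorem 1.** The conditions imply $\alpha<1/2$ and $\beta<\gamma/2$, so $\mathcal E_c=s^2m$. For a small rational $\delta>0$, let
$$
n=\big\lceil(s^2m)^{2/(1-8\delta)}\big\rceil .
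$$
Take a planted clique instance on $6n$ vertices. Its clique fraction $p$ is of order $n^{-1/2-\delta}$. Put
$$
s_1=s/\ell,\qquad m_1=m/\ell,\qquad n_1=n_2=\lceil s_1/p\rceil,\qquad n_3=\lceil m_1/p\rceil .
$$
Since $s^2m\le n^{1/2-4\delta}$, we have $n_1,n_3=o(n)$ and $n_1n_2n_3=O(n^{2-\delta})$. Moreover, $1/p=(s^2m)^{1+O(\delta)}$. The two strict inequalities in the theorem therefore give $n_1\le N/2$ and $n_3\le T/4$ for small $\delta$.

Choose disjoint vertex sets $V_1,V_3,V_4,\dots,V_7$ of sizes $n_1,n_3,n,\dots,n$, and put $V_2=V_1$. Apply (F3) to the blocks between distinct sets. Then use two rounds of (F2) to obtain four independent copies of each block. Because $E$ contains no pair within $O$, these copies supply all the matrices in (3). Here $\mu=1/(2\log n)$, or $\mu=0$ under the null, and $K_v$ is the part of the clique in $V_v$. In particular, $K_1=K_2$.

The sizes $|K_v|$ are hypergeometric, so $|K_v|=pn_v+O_P(\sqrt{pn_v})$ and Proposition 1 applies w.h.p. Its signal is $\theta_0\{1+O_P((pn)^{-1/2})\}$, where $\theta_0=\kappa\mu^{18}p^4n^2$ is known. Replacing the signal by $\theta_0$ moves the mean by squared distance
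$$
O_P\big(\theta_0^2\,\Pi p^3/(pn)\big)=O_P(\Pi p^4)=o_P(1),
$$
where we used $\theta_0^2\le p^2n$. By (F1), this change is negligible. Finally, $\theta_0=n^{-4\delta}/\ell^{O(1)}$, so Lemma 2 applies on taking $\delta$ small. ∎

**Proof of Theorem 2.** For a small rational $\zeta>0$, put $d=\lfloor N^\zeta\rfloor$. Let $r_1,r_3$ be the largest integers such that
$$
\zeta(r_1+1)\le(2\alpha)\wedge1,\qquad \zeta(r_3+1)\le(2\beta)\wedge\gamma,
$$
and let $r=2r_1+r_3$. Take a bipartite instance with sides $d$ and $d^{4r}$. By (F3), (F2) and Proposition 2, we obtain $\theta\mathbf 1_K^{\circ r}+G$, with $|K|=\lfloor d^{1/2-\delta}\rfloor$ and $\theta=d^{-4r\delta}/\ell^{O(1)}$.

Merge the modes into groups of sizes $r_1,r_1,r_3$. The resulting tensor has dimensions $d_1=d^{r_1}\le N/2$ and $d_3=d^{r_3}\le T/4$. Its supports have sizes $s_1=|K|^{r_1}\le s/\ell$ and $m_1=|K|^{r_3}\le m/\ell$. By maximality of $r_1,r_3$, and since $r\zeta\le2+\gamma$,
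$$
\theta^2s_1^2m_1\ge\mathcal E_c\,N^{-3\zeta-9(2+\gamma)\delta}/\ell^{O(1)}.
$$
Taking $\zeta$ and $\delta$ small verifies the assumptions of Lemma 2. ∎

**Proof of Corollary 1.** For (a), repeat the proof of Theorem 1 with $V_1=V_2=V_3$ and $s_1=m_1=m=s=N^\alpha$. Since $\alpha<1/4$, we have $n_1\le N$ for small $\delta$. Pad to size $N$ and apply one random permutation to all three modes. Use (F2) to lower the signal until a planted entry is positive with probability $1/2+N^{-\varepsilon}$. Declare a triple $i<j<k$ a hyperedge if its entry is positive.

Given its size, the planted set is uniform. That size is hypergeometric. Since $n_1=o(n)$, it is within $o(1)$ in TV of $\mathrm{Bin}(n_1,p)$ (Diaconis and Freedman, 1980). Both this law and $\mathrm{Bin}(N,s/N)$ are within $o(1)$ of $\mathrm{Poisson}(s)$, because their success probabilities vanish and $|pn_1-s|\le p$.

For the first claim of (b), use Proposition 2 with small $\delta$ and with $d\le N$ chosen so that $\lfloor d^{1/2-\delta}\rfloor=\lfloor N^\alpha\rfloor$. Then pad, permute, lower the signal and take signs as before. For tensor PCA, take $d=N$ and apply the same Haar orthogonal matrix to every mode. The spike has a uniform direction and strength $\theta|K|^{r/2}=N^{r/4-O(r\delta)}/\ell^{O(1)}$, which can be lowered to $N^{r/4-\varepsilon}$. ∎

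### A.5 Proof of Theorem 3

In this section, $\lesssim$, $\gtrsim$ and $\asymp$ hide constants and powers of $\ell$. The scalar deviation bounds for network statistics follow from Hoeffding's inequality. They fail with probability $e^{-\Omega(\ell^2)}$, and so hold simultaneously over all indices.

**Differences.** For $q=(t,t')$, put $z_q=w_t-w_{t'}$. The logits are bounded, so the mean value theorem gives, for $i\ne j$,
$$
\mathbb EB^q_{ij}=\lambda\,a^q_{ij}\,z_q\,u_iu_j,\qquad 0<c_\tau\le a^q_{ij}\le1/4. \tag{11}
$$
At most $m$ of the $z_q$ are nonzero, and all satisfy $|z_q|\le2\ell$.

By (C2) and (C3), the smaller of the sets $\{t:w_t>0\}$ and $\{t:w_t<0\}$ has size between $|\mathcal A|/(1+\ell)$ and $T/2$. A pair with exactly one member in this set has $|z_q|\ge1$. In each batch, the number of such pairs has mean $\nu\gtrsim m$ and variance $O(\nu+\nu^2/T)$. It is therefore $\gtrsim m$ w.h.p., and we condition on such a pairing.

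**The case $\alpha\le1/2$.** Since $\lambda<1$, the assumption in (a) forces $\beta>\gamma/2$ and $\lambda^2m\ge N^{2\varepsilon}\sqrt T$. The statistic in step 2 has mean zero unless $i,j,k\in H$. In that case its mean has sign $\operatorname{sign}(u_iu_j)$ and magnitude $\gtrsim\lambda^2m$. Its deviation is at most $\ell\sqrt T$. Hence $\hat u=\pm\operatorname{sign}(u)$, and $\hat u=0$ under the null.

**The spectral step for $\alpha>1/2$.** W.h.p. each part $\mathcal N_j$ contains at least a quarter of $H$. We use two elementary facts.

First, let $P$ be a matrix with entries in $[a,\Lambda a]$, where $a>0$. Its leading singular vectors $x_0,y_0$ are positive, and their entries vary by a factor of at most $\Lambda$. It follows that $P-\Lambda^{-3}\|P\|x_0y_0^\top$ is entrywise nonnegative. This matrix has the positive singular pair $(x_0,y_0)$, so its norm is $(1-\Lambda^{-3})\|P\|$ by the Perron–Frobenius theorem. Thus $P$ has relative singular value gap at least $\Lambda^{-3}$.

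Second, let $\Xi$ be a $d_1\times d_2$ matrix with independent, centered, bounded entries. The usual net argument gives $\|\Xi\|=O(\sqrt{d_1+d_2})$, with failure probability $e^{-\Omega(d_1+d_2)}$. If $\Xi$ and a fixed matrix $Q$ have at most $N$ rows, it also gives $\|\Xi Q^\top\|=O(\sqrt N\|Q\|)$, with failure probability $e^{-\Omega(N)}$.

If $\beta\le\gamma/2$, then $\lambda s\ge N^\varepsilon\sqrt N$. Every block in step 3 has noise of norm $O(\sqrt N)$, so the selected block has a mean of norm $\gtrsim\lambda s$.

If $\beta>\gamma/2$, then $\mathcal E\ge N^{2\varepsilon}N\sqrt T$. Write the matrix in step 3 as $X_1X_2^\top$, where $X_j$ concatenates the blocks $B^q[\mathcal N_j,\mathcal N_3]$. The two factors are independent. By (11), $\|\mathbb EX_j\|\lesssim\sqrt{\mathcal E}$ and $\|\mathbb EX_1\,\mathbb EX_2^\top\|\asymp\mathcal E$. The second fact gives
$$
\|X_1X_2^\top-\mathbb EX_1\,\mathbb EX_2^\top\|\lesssim\sqrt N\big(\|X_2\|+\|\mathbb EX_1\|\big)\lesssim\sqrt{N\mathcal E}+N\sqrt T\lesssim N^{-\varepsilon}\mathcal E.
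$$

In both cases, after changing signs of rows and columns, the nonzero block of the mean satisfies the first fact with $\Lambda\lesssim1$. Wedin's theorem then gives $\|x-x_0\|\lesssim N^{-\varepsilon}$. Here $x_0$ is supported on $H\cap\mathcal N_1$, where its entries have magnitude $\asymp s^{-1/2}$ and the signs of $u$. If necessary we replace $u$ by $-u$, which leaves the model unchanged.

**The refinement step.** Condition on $x$, and fix $i$. The vectors $y$ and $r$ in step 4 use disjoint edges, so they are independent. The coordinates of each are independent and sub-Gaussian with bounded scale. Since $\sum_{j\in H}|x_j-x_{0j}|\lesssim\sqrt s\,N^{-\varepsilon}$, equation (11) gives
$$
\mathbb Ey_q=\lambda z_qb_q,\qquad \mathbb Er_q=\lambda z_qu_ib_q',\qquad\text{with positive } b_q\asymp s,\ \ b_q'\asymp\sqrt s .
$$
Given $h\neq0$, the statistic $\langle h,r\rangle/\|h\|$ is within $\ell$ of $u_i\Delta$, where
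$$
\Delta=\lambda\sum_qh_qz_qb_q'\big/\|h\|.
$$
Hence $\hat u_i=0$ whenever $u_i=0$. Under the null the same holds for every $i$, whatever the unit vector $x$.

If $\beta\le\gamma/2$, each nonzero $h_q$ has the sign of $z_q$, and $|h_q|\asymp\lambda s$ whenever $|z_q|\ge1$. Also $\|h\|\lesssim\lambda s\sqrt m$. Thus $\Delta\gtrsim\lambda\sqrt{sm}\ge N^\varepsilon$.

If $\beta>\gamma/2$, the sum $\sum_qy_qz_qb_q'$ has mean $\gtrsim\lambda s^{3/2}m$. Its deviation is $\lesssim\sqrt{sm}$, which is polynomially smaller. Since $\|h\|\lesssim\sqrt{\mathcal E}+\sqrt T$,
$$
\Delta\gtrsim\min\big\{\sqrt{\mathcal E/s},\ \mathcal E/\sqrt{sT}\big\}\ge N^\varepsilon .
$$
In both cases $\hat u_i=\operatorname{sign}(u_i)$ for every $i$.

**The time labels.** On the event $\hat u=\pm\operatorname{sign}(u)$, each $f_t$ equals a fixed linear statistic. A Taylor expansion and (C3) give
$$
|f_t-\bar f-\lambda bw_t|\lesssim\lambda^2s^2+s,\qquad b=\sum_{i<j}\sigma'(S_{ij})|u_iu_j|\gtrsim s^2 .
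$$
If $\lambda s\ge N^\varepsilon$, this error is polynomially smaller than $\lambda b$. By (C2), step 5 then returns $\operatorname{sign}(w)$. This proves (a).

**Exhaustive search.** Using the first batch, maximize $\sum_qz'_q\,x^\top B^qx$ over vectors $x,z'$ with entries in $\{0,\pm1\}$ and supports of size at most $s$ and $m$. There are $\exp\{O((s+m)\ell)\}$ choices. Under the null, Hoeffding's inequality and a union bound show that the maximum is at most $\ell\sqrt{s^2m(s+m)}$ w.h.p.

Under (1), the choice $x=\operatorname{sign}(u)$ and $z'=\operatorname{sign}(z)$ has mean $\gtrsim\lambda s^2m$ and deviation $\lesssim s\sqrt m$. This exceeds the null bound when $\mathcal E\ge N^\varepsilon(s+m)$, which proves (b). ∎

## References

Ahn, K., Medarametla, D. and Potechin, A. (2016). Graph matrices: norm bounds and applications. arXiv:1604.03423.

Andrews, D. F. and Mallows, C. L. (1974). Scale mixtures of normal distributions. *J. R. Stat. Soc. B* 36.

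Bai, H., Fan, X., Fang, K. and Zhang, Y. (2025). Common-individual embedding for dynamic networks with temporal group structure. arXiv:2510.16337.

Bandeira, A. S., Lucca, K., Nizić-Nikolac, P. and van Handel, R. (2025). Matrix chaos inequalities and chaos of combinatorial type. *STOC*.

Berthet, Q. and Rigollet, P. (2013). Complexity theoretic lower bounds for sparse principal component detection. *COLT*.

Brennan, M. and Bresler, G. (2020). Reducibility and statistical-computational gaps from secret leakage. *COLT*.

Brennan, M., Bresler, G. and Huleihel, W. (2018). Reducibility and computational lower bounds for problems with planted sparse structure. *COLT*.

Bresler, G. and Harbuzova, A. (2025). Computational equivalence of spiked covariance and spiked Wigner models via Gram–Schmidt perturbation. *COLT*.

Bresler, G. and Harbuzova, A. (2026). Average-case reductions for $k$-XOR and tensor PCA. Preprint.

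Choo, D. and d'Orsi, T. (2021). The complexity of sparse tensor PCA. *NeurIPS*.

Diaconis, P. and Freedman, D. (1980). Finite exchangeable sequences. *Ann. Probab.* 8.

Frieze, A. and Kannan, R. (2008). A new approach to the planted clique problem. *FSTTCS*.

Lei, J., Zhang, A. R. and Zhu, Z. (2024). Computational and statistical thresholds in multi-layer stochastic block models. *Ann. Statist.* 52.

Luo, Y. and Zhang, A. R. (2020). Open problem: average-case hardness of hypergraphic planted clique detection. *COLT*.

Luo, Y. and Zhang, A. R. (2022). Tensor clustering with planted structures: statistical optimality and computational limits. *Ann. Statist.* 50.

Lyu, Z. and Xia, D. (2023). Optimal estimation and computational limit of low-rank Gaussian mixtures. *Ann. Statist.* 51.

Ma, Z. and Wu, Y. (2015). Computational barriers in minimax submatrix detection. *Ann. Statist.* 43.

MacDonald, P. W., Levina, E. and Zhu, J. (2022). Latent space models for multiplex networks with shared structure. *Biometrika* 109.

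Tropp, J. A. (2015). An introduction to matrix concentration inequalities. *Found. Trends Mach. Learn.* 8.

Wang, L., Zhang, Z. and Dunson, D. (2019). Common and individual structure of brain networks. *Ann. Appl. Stat.* 13.

Zhang, A. and Xia, D. (2018). Tensor SVD: statistical and computational limits. *IEEE Trans. Inform. Theory* 64.
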